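# Coloring with $n^{\delta}$ Colors in Subexponential Time via a Spectral Relaxation of Optimal Transport

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k$ and every $\delta>0$, we give a deterministic algorithm which colors any $k$-colorable graph on $n$ vertices with $O(n^{\delta})$ colors in time $2^{O(n^{\delta})}$. In the same time, we find an independent set of size $\Omega(n^{1-\delta})$ in any graph which has one of linear size. The earlier algorithms known to us need time $\exp(n^{1-O(\delta)})$, even for $k=3$. It follows that, under the Exponential Time Hypothesis, neither task is NP-hard for any $\delta>0$. The algorithm minimizes the $\ell_\rho$-norm of the spectrum of a transport plan supported on the edges of the graph. This is a spectral version of the $\ell_\rho$-relaxation of optimal transport of Charikar, Chen, Ré and Waingarten.

## 1 Introduction

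Our subject is approximate graph coloring. The input is an $n$-vertex graph which is promised to be $k$-colorable for a constant $k$, and the task is to color it properly with few colors. A closely related task is to find a large independent set in a graph whose independence number $\alpha(G)$ is at least $\varepsilon n$.

Both problems have a wide gap between algorithms and hardness. Polynomial-time algorithms lose a fixed power of $n$, already for $k=3$. Hardness results for constant $k$, such as [KLS00, DMR09, BBKO21], concern far smaller numbers of colors. Without the promise, a polynomial loss is necessary, since it is NP-hard to approximate either the chromatic number or $\alpha(G)$ within $n^{1-\delta}$ [H99, FK98, Z07]. It is therefore natural to ask whether some polynomial loss remains NP-hard to avoid under the promise. We show that the answer is no, unless NP has subexponential algorithms.

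### 1.1 Related Work: Trading Time for Colors

For 3-colorable graphs, Wigderson [W83] used $O(\sqrt n)$ colors in polynomial time, and Karger, Motwani and Sudan [KMS98] used $\tilde O(n^{1/4})$. A long line of refinements brought the exponent slightly below $1/5$ (see [KTY24] and its references). For larger $k$, the bound of [KMS98] is $\tilde O(n^{1-3/(k+1)})$. Alon and Kahale [AK98] gave a similar bound for independent sets.

With more time, an $r$-approximation to either problem can be found in time $2^{O(n/r)}\mathrm{poly}(n)$ by solving $r$ blocks of vertices exactly, and [BCLNN19] improves on this. Atserias and Dalmau [AD22] studied the trade-off for 3-colorable graphs. For a loss of $n^\delta$, all of these methods take time $\exp(n^{1-O(\delta)})$, which approaches exhaustive search as $\delta\to0$. For independent sets without the promise, such a running time is necessary under the (randomized) Exponential Time Hypothesis [CLN13].

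### 1.2 Related Work: Threshold Rank

Arora, Barak and Steurer [ABS10] gave a subexponential algorithm for Unique Games by means of a dichotomy. If a graph has few large eigenvalues (low *threshold rank*), one searches their span, as in [K11]. If it has many, the trace of a power of the random walk reveals a small non-expanding set. See [S10, OW12] for refinements.

The closest work to ours is by Arora and Ge [AG11], who asked how far these ideas go towards $n^\delta$ colors. They handled 3-colorable graphs of low threshold rank and distance-transitive graphs, and left general graphs open. Bafna, Hsieh and Kothari [BHK25] handle one-sided expanders. The difficulty in general graphs is that the decomposition of [ABS10] discards a fraction of the edges, whereas a coloring must respect all of them.

### 1.3 Our Contributions

We consider two questions.

1. Can $k$-colorable graphs be colored with $n^\delta$ colors in time $\exp(n^\delta)$, for every $\delta>0$?
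2. Is there any choice of constants $k$ and $\delta>0$ for which coloring $k$-colorable graphs with $n^\delta$ colors is NP-hard?

The answer to the first is yes. Consequently the answer to the second is no, assuming the Exponential Time Hypothesis (ETH).

One step of our algorithm adapts an idea of Charikar, Chen, Ré and Waingarten [CCRW23]. They replace the linear objective of optimal transport by an $\ell_\rho$-norm, which favors plans that are spread out. The optimality conditions of the new problem involve a kernel. Kernels can be handled by hashing, and the large loss of the hash functions does not enter the final approximation. In our step, the norm is taken on the eigenvalues of the transport plan instead of its entries. The full proof rests on two statements.

- Every independent set lies, up to a few vertices, in one of subexponentially many *containers*. Each container has a family of hash functions with small buckets, under which every edge collides with constant probability.
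- Given such a family, *constantly many* of its functions suffice to make every edge collide, after passing to an $n^{-\gamma}$ fraction of the vertices. Here $\gamma>0$ is arbitrarily small, no matter how small the constant collision probability is.

**Outline.** Section 2 defines the relaxation, states the main theorem and sketches its proof. Section 3 gives the algorithm and proves the theorem, assuming two sub-routines. The appendices construct the sub-routines.

## 2 The Definition of Spectral $\ell_\rho$-Transports

Let $G$ be a graph on a set $V$ of $N$ vertices. We identify a matching with its symmetric $0/1$ adjacency matrix in $\mathbb R^{V\times V}$. For $C\subseteq V$ and an integer $b$, let $\mathcal P_b(C)$ be the convex hull of the matchings of $G[C]$ with exactly $b$ edges.

A matrix $P\in\mathcal P_b(C)$ is a partial transport plan. It moves $2b$ units of mass along edges, and each vertex sends and receives at most one unit. It is symmetric and non-negative with row sums at most $1$, so its eigenvalues lie in $[-1,1]$. For an even integer $\rho$, define
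$$\mathcal S_\rho(C)=\min\left\{(\operatorname{tr}P^\rho)^{1/\rho}:P\in\mathcal P_b(C)\right\}.$$
For $\rho=2$ this is the entrywise $\ell_2$-norm, which is the objective of [CCRW23] for uniform weights and unit costs, up to normalization. We will take $\rho=\Theta(\log N)$.

**Notation for Running Time Bounds.** The parameters $k,d,\varepsilon,\delta,\gamma,c$ are rational constants. The notation $O(\cdot)$, $\Omega(\cdot)$, $\mathrm{poly}(\cdot)$ and the phrase "sufficiently large" may depend on them. We write $\langle P,Q\rangle=\sum_{u,v}P(u,v)Q(u,v)$.

**Theorem 1.** *Fix $\varepsilon,\delta\in(0,1)$ and an integer $k\ge 2$. There are deterministic algorithms which take an $n$-vertex graph $G$, run in time $2^{O(n^\delta)}$, and have the following guarantees.*

- *If $\alpha(G)\ge\varepsilon n$, the first outputs an independent set of size $\Omega(n^{1-\delta})$.*
- *If $G$ is $k$-colorable, the second outputs a proper coloring with $O(n^\delta)$ colors.*

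Decreasing $\delta$ improves the running time and the approximation together. This has the following consequence.

**Corollary 2.** *Suppose $\mathrm{NP}\not\subseteq\bigcap_{\eta>0}\mathrm{DTIME}(2^{n^\eta})$, as is implied by ETH. Then neither task in Theorem 1 is NP-hard, for any constants $k,\varepsilon,\delta$. Moreover, SAT has no PCP with logarithmic randomness, $O(1)$ free bits, constant completeness and soundness $n^{-\Omega(1)}$.*

**Remark (The constants).** Lemma 10 is proved by compactness, so the hidden constants are not explicit. For fixed parameters, the algorithm needs only finitely many such constants. We do not obtain polynomial time, nor an explicit bound when $\delta$ tends to $0$ with $n$.

### 2.1 Proof of Theorem 1 Overview

Let $A$ be an unknown independent set of linear size, and let $K$ be a small power of $n$. We maintain a set $C$ which contains most of $A$, as in the container method of Kleitman and Winston [KW82]. At each step we approximately solve $\mathcal S_\rho(C)$, with $b$ a small constant fraction of $N$.

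**A Spread Plan Shrinks the Container.** Suppose $\operatorname{tr}P^\rho\le K^2$. Then $P$ has few large eigenvalues, so the vector $P\mathbf 1_A$ can be guessed approximately from $\mathrm{poly}(K)$ bits. This vector vanishes on $A$. If it is large on many vertices, we remove them from $C$. Otherwise $A$ carries little of the mass of $P$, and we remove the vertices which do carry it. Either way $C$ loses $\Omega(N)$ vertices, few of which are in $A$.

**A Concentrated Optimum Gives a Kernel.** Suppose instead that the minimizer has $\operatorname{tr}P^\rho>K^2$. The gradient of the objective is proportional to $P^{\rho-1}$, so optimality says that $\langle P^{\rho-1},M\rangle\ge\operatorname{tr}P^\rho$ for every matching $M$ with $b$ edges. After a few vertices are deleted, the kernel $P^{\rho-1}(u,v)$ is therefore large on *every* edge, including those which $P$ does not use. From this kernel we build hash functions with buckets of size at most $N/K$, under which every edge collides with constant probability. We color the buckets recursively.

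**Augmenting the Hash Functions to Keep Every Edge.** If each edge collides under one of $m$ hash functions, the product of the $m$ colorings is proper. Plain sampling needs $m=\Theta(\log N)$, and the product then has too many colors.

We reduce $m$ to a constant. All hash values of a vertex together carry at most $\log N$ bits. We deduce that the values shared by the endpoints of an edge nearly determine one of $m$ sampled hash values, even when that value is not itself shared. So each vertex can write down $m$ short lists, such that each of its neighbors has a hash value on one of them. An isolation step then forces collisions. The product of the list sizes must be at most about $N^\gamma$, and achieving this requires a careful choice of $m$.

## 3 A Recursive Algorithm

### 3.1 Preprocessing into Containers

A *hash function* on $C$ is a partition of $C$ into *buckets*, and $h(u)$ denotes the bucket of $u$. It *keeps* an edge $uv$ if $h(u)=h(v)$. A sequence $h_1,\dots,h_T$ is a *$c$-hashing* of $G[C]$ if every edge of $G[C]$ is kept by at least $cT$ of its members.

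**Lemma 3 (Guarantees on Decompose).** *For every integer $d\ge2$ and $\varepsilon\in(0,1)$ there is $c\in(0,1)$ such that the following holds for sufficiently large integers $K$. Given a graph $G$ with $K<N\le K^d$ vertices, an algorithm running in time $2^{O(K^3\log K)}$ outputs a list of sets $C\subseteq V$ such that:*

- *each $C$ comes with a $c$-hashing of $G[C]$ with $T=O(\log N)$ members, whose buckets have size at most $N/K$;*
- *for every independent set $A$, some $C$ on the list has $|A\setminus C|\le\varepsilon N/2$.*

The proof is in Appendices A and B.

### 3.2 Description of the Algorithm

The second sub-routine is constructed in Appendix C.

**Lemma 4 (Guarantees on Isolate).** *For all $c,\gamma\in(0,1)$ there is an integer $m_0=m_0(c,\gamma)$ with the following property. Let $h_1,\dots,h_T$ be a $c$-hashing of $G[C]$, where $|C|\le N$ and $N\ge2$. For each $m\in[m_0]$ and $x\in[T]^m$, one can compute in time $\mathrm{poly}(N,T)$ a set $C_x\subseteq C$ and a non-empty list $\mathcal U_x$ of subsets of $C_x$ such that:*

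1. *for every $U\in\mathcal U_x$, every edge of $G[U]$ is kept by one of $h_{x_1},\dots,h_{x_m}$;*
2. *every $v\in C_x$ lies in at least an $N^{-\gamma}\big(8(T+1)^{m_0}\big)^{-m_0}$ fraction of the sets in $\mathcal U_x$;*
3. *for every $v\in C$ there is $m\in[m_0]$ such that $\Pr_{x\sim[T]^m}[v\in C_x]\ge3/4$.*

We now define an algorithm $\mathrm{Find}_{d,\varepsilon,\gamma}$, for $\varepsilon,\gamma\in(0,1)$, by induction on $d$. For $d\ge 2$ it uses the following parameters.

- **Collision probability:** $c$ is given by Lemma 3 for $d$ and $\varepsilon$.
- **Number of hash functions:** $m_0=m_0(c,\gamma/(3d))$. Isolate is run with these arguments.
- **Accuracy of the recursive calls:** $\varepsilon'=\varepsilon/(16m_0)$ and $\gamma'=\gamma/(3m_0)$.

> **Algorithm** $\mathrm{Find}_{d,\varepsilon,\gamma}(G,K)$
>
> **Input:** an integer $K$ and a graph $G$ with $N\le K^d$ vertices.
>
> If $N\le K$, return a maximum independent set, found by exhaustive search. Otherwise run Decompose, and do the following for every container $C$ with its hashing $h_1,\dots,h_T$.
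>
> - **Color the buckets.** For every $i\in[T]$ and every bucket $W$ of $h_i$, start with $W'=W$. While $|W'|\ge\varepsilon'|W|$, compute $I=\mathrm{Find}_{d-1,\varepsilon',\gamma'}(G[W'],K)$. If $|I|<|W'|K^{-\gamma'}$, stop. Otherwise give $I$ the next color in $1,2,\dots$ and remove it from $W'$. The numbering restarts in each bucket. Call the resulting partial coloring of $C$ by the name $\chi_i$.
> - **Take products.** For every $m\in[m_0]$, $x\in[T]^m$ and $U\in\mathcal U_x$, let $U'$ be the set of vertices of $U$ on which $\chi_{x_1},\dots,\chi_{x_m}$ are all defined. Split $U'$ into classes according to the tuple $(\chi_{x_1}(v),\dots,\chi_{x_m}(v))$.
>
> Return the largest class seen, or the empty set if there is none.

Buckets have size at most $N/K\le K^{d-1}$, so the recursive calls are well defined.

### 3.3 Analysis of the Algorithm

**Lemma 5 (Validity and Running Time).** *For sufficiently large $K$, $\mathrm{Find}_{d,\varepsilon,\gamma}$ returns an independent set in time $2^{O(K^3\log K)}$.*

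*Proof.* We use induction on $d$. The case $N\le K$, which includes $d=1$, is immediate. An edge inside $U'$ lies in a bucket of some $h_{x_j}$ by Lemma 4(1). The coloring $\chi_{x_j}$ is proper on that bucket by induction, so the endpoints receive different tuples. Hence every class is independent.

There are $2^{O(K^3\log K)}$ containers. Each causes $\mathrm{poly}(K)$ recursive calls and $\mathrm{poly}(K)$ other work, and the recursion has constant depth. ∎

**Lemma 6 (Size of the Output).** *For sufficiently large $K$, if $\alpha(G)\ge\varepsilon N$, then $\mathrm{Find}_{d,\varepsilon,\gamma}$ returns at least $NK^{-\gamma}$ vertices.*

*Proof.* We again use induction on $d$. If $N\le K$, the claim holds once $K^{-\gamma}\le\varepsilon$. Otherwise, fix an independent set $A$ with $|A|\ge\varepsilon N$, and a container with $|A\cap C|\ge\varepsilon N/2$.

Consider a bucket $W$. Each color removes at least $\varepsilon'|W|K^{-\gamma'}$ vertices, so at most $K^{\gamma'}/\varepsilon'$ colors are used. When the loop ends, either $|W'|<\varepsilon'|W|$, or $\alpha(G[W'])<\varepsilon'|W'|$ by induction. In both cases at most $\varepsilon'|W|$ vertices of $A\cap W$ are uncolored. Thus each $\chi_i$ leaves at most $\varepsilon'N$ vertices of $A\cap C$ uncolored.

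Let $A'$ consist of the vertices of $A\cap C$ which are uncolored in at most $T/(4m_0)$ of the colorings. By averaging,
$$|A'|\ge\varepsilon N/2-4m_0\varepsilon'N=\varepsilon N/4.$$

Choose $m\in[m_0]$, then $x\in[T]^m$, then $U\in\mathcal U_x$, each uniformly at random. Fix $v\in A'$. With probability at least $1/m_0$, the value $m$ is one given for $v$ by Lemma 4(3). In that case $v\in C_x$ with probability at least $3/4$, and all of $\chi_{x_1}(v),\dots,\chi_{x_m}(v)$ are defined with probability at least $3/4$. Both events depend only on $x$, and they hold together with probability at least $1/2$. By Lemma 4(2), and since $N\le K^d$ and $T=O(\log K)$,
$$\Pr[v\in U']\ge\frac{1}{2m_0}\cdot\frac{N^{-\gamma/(3d)}}{(8(T+1)^{m_0})^{m_0}}\ge\frac{K^{-\gamma/3}}{(\log K)^{O(1)}}.$$

So some choice has $|U'|\ge NK^{-\gamma/3}/(\log K)^{O(1)}$. This set is split into at most $(K^{\gamma'}/\varepsilon')^{m_0}=O(K^{\gamma/3})$ classes. The largest has at least $NK^{-\gamma}$ vertices when $K$ is sufficiently large. ∎

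### 3.4 Proof of Theorem 1

Graphs of bounded size are solved exactly, so assume $n$ is large. Let $d=\lceil4/\delta\rceil$, $K=\lceil n^{1/d}\rceil$ and $\gamma=1/2$. Then $K^3\log K=O(n^\delta)$. By Lemmas 5 and 6, $\mathrm{Find}_{d,\varepsilon,\gamma}(G,K)$ runs in time $2^{O(n^\delta)}$ and returns an independent set of size at least $n/K\ge n^{1-\delta}$.

If $G$ is $k$-colorable, every induced subgraph on $N$ vertices has an independent set of size at least $N/k$. We repeatedly run $\mathrm{Find}_{d,1/k,\gamma}$ on the uncolored vertices, with the same $K$, and give its output a new color. Each round colors at least a $1/K$ fraction of the remaining vertices. The number of rounds is therefore $O(K\log n)=O(n^\delta)$. ∎

*Proof of Corollary 2.* A polynomial-time reduction produces graphs with at most $n^a$ vertices, for some constant $a$. For any $\eta>0$, Theorem 1 with parameter $\min\{\delta,\eta/a\}/2$ solves these instances in time $2^{O(n^{\eta/2})}$.

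Now take a PCP with $R\le n^a$ random strings, $f$ free bits, completeness $c_0$ and soundness $n^{-s}$. Its FGLSS graph [FGLSS96, BGS98] has at most $2^fR$ vertices. The independence number is at least $c_0R$ on yes-instances and at most $n^{-s}R$ on no-instances. Apply Theorem 1 with $\varepsilon=c_02^{-f-1}$ and an arbitrarily small $\delta<s/a$. On yes-instances it finds $\Omega(R^{1-\delta})$ independent vertices. This exceeds $n^{-s}R$ for large $n$, so it distinguishes the two cases. ∎

## 4 Open Problems

- **Fewer colors.** Can 3-colorable graphs be colored with $\mathrm{polylog}(n)$ colors in time $2^{O(n^\delta)}$? The only source of a polynomial loss in our algorithm is the factor $N^{-\gamma}$ in Lemma 4.
- **Less time.** Corollary 2 rules out NP-hardness for $n^\delta$ colors under ETH. Can $n^\delta$ colors be achieved in polynomial or quasi-polynomial time?

## Appendix A: Basic Properties of $\mathcal S_\rho(C)$

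Throughout Appendices A and B we work in the setting of Lemma 3, with
$$\xi=\varepsilon/16,\qquad\beta=\xi^4,\qquad\lambda=\xi^{10},\qquad b=\lceil\xi N\rceil.$$
Let $\rho$ be the largest even integer with $\lambda^{-\rho}\le K$. For sufficiently large $K$ we have $b\le2\xi N$ and $\rho\ge4$. Since $K<\lambda^{-2\rho}$ and $N\le K^d$,
$$N^{1/\rho}\le\lambda^{-2d}.\tag{1}$$

Call $P\in\mathcal P_b(C)$ *spread* if $\operatorname{tr}P^\rho\le K^2$. Call it *stationary* if it is not spread and $\langle P^{\rho-1},M\rangle\ge\frac12\operatorname{tr}P^\rho$ for every matching $M$ of $G[C]$ with $b$ edges.

We will twice use isolation by pairwise independence, as in [VV86]. Let $Z$ be a finite set and $p$ a power of $1/2$. Affine maps over a field of characteristic two give an explicit list of $\mathrm{poly}(|Z|,1/p)$ subsets of $Z$, whose uniformly random member $R$ contains each element with probability $p$ and each pair with probability $p^2$. We call $R$ a *$p$-sample*. If $y\in Y\subseteq Z$ and $p|Y|\le1/2$, then
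$$\Pr[R\cap Y=\{y\}]\ge p-|Y|p^2\ge p/2.\tag{2}$$

### A.1 Computing a Plan

**Lemma 7.** *If $\mathcal P_b(C)$ is non-empty, then a spread or stationary $P\in\mathcal P_b(C)$ can be found in time $\mathrm{poly}(N)$.*

*Proof.* We use the Frank–Wolfe method [FW56], starting from any matching with $b$ edges. While $P$ is not spread, compute a matching $M$ with $b$ edges which minimizes $\langle P^{\rho-1},M\rangle$. This is a weighted matching problem, solvable in polynomial time [E65]. If the minimum is at least $\frac12\operatorname{tr}P^\rho$, then $P$ is stationary. Otherwise replace $P$ by $P+s\Delta$, where $\Delta=M-P$ and $s=1/(4\rho N)$.

Let $P_t=P+t\Delta$ and $g(t)=\operatorname{tr}P_t^\rho$. Then
$$g'(0)=\rho\left(\langle P^{\rho-1},M\rangle-\operatorname{tr}P^\rho\right)\le-\rho/2.$$
For $t\in[0,1]$ the operator norm of $P_t$ is at most $1$. Also $\|\Delta\|_F^2\le\|M\|_F^2+\|P\|_F^2\le2N$, because both matrices are non-negative. Hence
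$$g''(t)=\rho\sum_{i=0}^{\rho-2}\operatorname{tr}\left(P_t^i\Delta P_t^{\rho-2-i}\Delta\right)\le2\rho^2N.$$
So $g(s)-g(0)\le-s\rho/2+s^2\rho^2N=-1/(16N)$. The objective lies in $[0,N]$, so there are at most $16N^2$ updates. All entries remain rationals of polynomial length. ∎

### A.2 Spread Plans

**Lemma 8.** *Given a spread $P\in\mathcal P_b(C)$, one can list in time $2^{O(K^3\log K)}$ subsets $X\subseteq C$, each of size at least $\beta N$, such that for every independent set $A$ of $G$, some listed $X$ has $|X\cap A|\le\xi|X|$.*

*Proof.* Let $\tilde P=P^{\rho+1}(P^\rho+\lambda^\rho I)^{-1}$. An eigenvalue $x$ of $P$ becomes $x\cdot x^\rho/(x^\rho+\lambda^\rho)$. Considering the cases $|x|\le\lambda$ and $|x|>\lambda$ shows that $\|P-\tilde P\|\le\lambda$. Moreover,
$$\|\tilde P\|_F^2\le\sum_x\frac{x^\rho}{x^\rho+\lambda^\rho}\le\lambda^{-\rho}\operatorname{tr}P^\rho\le K^3.$$

*The list.* Let $q=\lceil K^3/\lambda^2\rceil$. For each of the at most $(N+1)^q$ vectors $z\in\mathbb Z_{\ge0}^V$ with $\|z\|_1\le q$, put $\hat y=(N/q)\tilde Pz$ and
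$$X_1=\{u\in C:\hat y(u)\ge\beta\},\qquad X_0=\{u\in C:(P\mathbf 1)(u)\ge\xi\}.$$
List $X_1$ if $|X_1|\ge\beta N$, and list $X_0$ otherwise. The row sums of $P$ are at most $1$ and add up to at least $2\xi N$, so $|X_0|\ge\xi N\ge\beta N$.

*A good guess exists.* Fix $A$ and let $y=P\mathbf 1_A$. We use Maurey's sampling argument. Draw $q$ vertices uniformly and independently, and let $z$ count the occurrences of those which lie in $A$. Then $\mathbb E\hat y=\tilde P\mathbf 1_A$, and
$$\mathbb E\|\hat y-\tilde P\mathbf 1_A\|_2^2\le(N/q)\|\tilde P\|_F^2\le\lambda^2N.$$
So some $z$ has $\|\hat y-y\|_2\le2\lambda\sqrt N$, and hence $\|\hat y-y\|_1\le2\lambda N$. Fix this $z$.

*The case $|X_1|\ge\beta N$.* Since $A$ is independent, $y$ vanishes on $A$. Therefore
$$|X_1\cap A|\le2\lambda N/\beta\le(2\lambda/\beta^2)|X_1|\le\xi|X_1|.$$

*The case $|X_1|<\beta N$.* The vector $y$ has entries in $[0,1]$ and vanishes outside $C$. So $\|y\|_1\le|X_1|+\beta N+2\lambda N\le4\beta N$. By symmetry of $P$,
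$$\|y\|_1=\sum_{u\in A}(P\mathbf 1)(u)\ge\xi|X_0\cap A|.$$
Thus $|X_0\cap A|\le4\xi^3N\le4\xi^2|X_0|\le\xi|X_0|$. ∎

### A.3 Stationary Plans

The passage from a large trace to small sets in the next proof follows [ABS10, S10], and the hash functions are a form of min-hashing [B97]. Stationarity is what makes the conclusion hold for every edge.

Let $\Lambda=4\lambda^{-4d}/\xi$, $c=1/(64\Lambda^2)$ and $T=\lceil5\log_2N/c\rceil$.

**Lemma 9.** *Given a stationary $P\in\mathcal P_b(C)$, one can find in time $\mathrm{poly}(N)$ a set $C'\subseteq C$ with $|C\setminus C'|\le5\xi N$, and a $c$-hashing $h_1,\dots,h_T$ of $G[C']$ whose buckets have size at most $N/K$.*

*Proof.* Write $\operatorname{tr}P^\rho=\sigma N$, so that $K^2/N<\sigma\le1$.

*Deleting vertices.* Call an edge $uv$ of $G[C]$ light if $P^{\rho-1}(u,v)<\sigma$. A matching $M$ of $b$ light edges would have $\langle P^{\rho-1},M\rangle<2b\sigma\le\sigma N/2$, which stationarity forbids. So a maximal matching of light edges covers fewer than $2b\le4\xi N$ vertices. Delete them. No light edge remains.

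Let $Q=P^{\rho/2}+P^{\rho/2-1}$, with rows $q_u$. This matrix is symmetric and non-negative, with row sums at most $2$. Hölder's inequality and (1) give
$$\sum_u\|q_u\|_2^2=\operatorname{tr}Q^2\le4\operatorname{tr}P^{\rho-2}\le4N^{2/\rho}(\sigma N)^{1-2/\rho}\le4\lambda^{-4d}\sigma N.$$
Delete also the vertices with $\|q_u\|_2^2>\Lambda\sigma$, of which there are at most $\xi N$. Let $C'$ be what remains of $C$. Since $Q^2\ge2P^{\rho-1}$ entrywise, every edge $uv$ of $G[C']$ has $\langle q_u,q_v\rangle\ge2\sigma$.

*From the kernel to sets.* Let $\theta=\sigma/4$ and $z_u(w)=\lfloor q_u(w)/\theta\rfloor$. Then
$$\langle q_u,q_v\rangle-\theta^2\langle z_u,z_v\rangle=\langle q_u-\theta z_u,q_v\rangle+\langle\theta z_u,q_v-\theta z_v\rangle\le4\theta=\sigma.$$
Put $J=\Lambda\sigma/\theta^2=16\Lambda/\sigma$, so that $1\le J=O(N)$. We have $\|z_u\|_2^2\le J$ for $u\in C'$, and $\langle z_u,z_v\rangle\ge J/\Lambda$ for edges $uv$ of $G[C']$.

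For $u\in C'$, define
$$Y_u=\{(w,t)\in V\times\mathbb Z:1\le t\le z_u(w)^2\}.$$
Then $|Y_u|\le J$. For an edge $uv$, the Cauchy–Schwarz inequality gives
$$|Y_u\cap Y_v|=\sum_w\min\{z_u(w),z_v(w)\}^2\ge\frac{\langle z_u,z_v\rangle^2}{\sum_w\max\{z_u(w),z_v(w)\}^2}\ge\frac{J}{2\Lambda^2}.$$
If $(w,t)\in Y_u$, then $Q(u,w)\ge\theta$. So each pair $(w,t)$ lies in at most $2/\theta<8N/K^2\le N/K$ of the sets $Y_u$.

*From sets to hash functions.* Let $R$ be a $p$-sample of $\bigcup_uY_u$, with $1/(8J)<p\le1/(4J)$. If $R\cap Y_u=\{y\}$, place $u$ in the bucket labelled $y$. Otherwise give $u$ a bucket of its own. All buckets have size at most $N/K$.

An edge $uv$ is kept whenever $R\cap(Y_u\cup Y_v)$ is a single element of $Y_u\cap Y_v$. By (2), this has probability at least $\frac{J}{2\Lambda^2}\cdot\frac p2\ge2c$.

*Selecting $T$ functions.* We pick $h_1,\dots,h_T$ one at a time from this family of polynomial size. Each is chosen to minimize $\sum_e2^{-n_e}$, where $e$ ranges over the edges of $G[C']$ and $n_e$ counts the chosen functions which keep $e$. A random choice multiplies the sum by at most $1-c$ in expectation. So at the end $2^{-n_e}\le N^2(1-c)^T$ for every edge, which gives $n_e\ge1.44\,cT-2\log_2N\ge cT$. ∎

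## Appendix B: Proof of Lemma 3

We explore a tree whose nodes are subsets of $V$, starting from the root $V$. At a node $C$ there are three cases.

- If $\mathcal P_b(C)$ is empty, delete the vertices of a maximal matching of $G[C]$. There are fewer than $4\xi N$ of them. Output the remaining set, which spans no edge, with $T$ copies of the partition into singletons.
- If Lemma 7 returns a stationary plan, output the set and the hashing from Lemma 9.
- If Lemma 7 returns a spread plan, create a child $C\setminus X$ for every $X$ listed by Lemma 8.

A child has at least $\beta N$ fewer vertices than its parent, so the depth is at most $1/\beta=O(1)$. The running time is therefore $2^{O(K^3\log K)}$. Every output satisfies the first guarantee.

For the second guarantee, fix an independent set $A$. Starting from the root, always move to a child with $|X\cap A|\le\xi|X|$. The removed sets are disjoint, so this path loses at most $\xi N$ vertices of $A$. Its leaf loses at most $5\xi N$ more. The total is at most $6\xi N\le\varepsilon N/2$. ∎

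## Appendix C: Augmenting Hash Functions to Keep Every Edge

We first prove two lemmas about monotone set functions, and then apply them to the information carried by the hash values of a vertex.

### C.1 Choosing a Scale

Let $f:2^{[T]}\to[0,1]$ be monotone under inclusion. For a non-empty $S\subseteq[T]$, let
$$F_r(S)=\mathbb E\,f(\{x_1,\dots,x_r\}),$$
where $x_1,\dots,x_r$ are independent and uniform in $S$. For a single $S$, the pigeonhole principle gives a bounded $r$ with $F_{2r}(S)\approx F_r(S)$. We need one $r$ which serves all dense sets at once. The proof passes to a limit, in the spirit of dense graph limits [LS06].

**Lemma 10.** *For all $c,\gamma\in(0,1)$ there is an integer $r_0(c,\gamma)$ with the following property. For every $T$ and every monotone $f:2^{[T]}\to[0,1]$, there is $r\in[r_0]$ such that every $S\subseteq[T]$ with $|S|\ge cT$ has a subset $S'$ with*
$$|S'|\ge cT/2\qquad\text{and}\qquad F_{2r}(S')-F_r(S')\le\gamma.$$

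*Proof.* Suppose not. Then for every $\ell$ there are $T$, $f$ and sets $S_1,\dots,S_\ell\subseteq[T]$ of density at least $c$, such that for each $r\le \ell$, every $S'\subseteq S_r$ of density at least $c/2$ has $F_{2r}(S')-F_r(S')>\gamma$.

*Step 1: a limit object.* Let $\Omega=\{0,1\}^{\mathbb N}$. In the $\ell$-th counterexample, map $x\in[T]$ to the point $\omega(x)\in\Omega$ whose $r$-th coordinate is $1$ exactly when $r\le\ell$ and $x\in S_r$. Let $x_1,x_2,\dots$ be independent and uniform in $[T]$. Let $\mu^{(\ell)}$ be the law of $\omega(x_1)$, and define measures on $\Omega^j$ by
$$\nu_j^{(\ell)}(E)=\mathbb E\Big[f(\{x_1,\dots,x_j\})\cdot\mathbf 1\{(\omega(x_1),\dots,\omega(x_j))\in E\}\Big].$$

There are countably many clopen sets, so along a subsequence of $\ell$ all these measures converge on every clopen set. The spaces are compact, so the limits extend to Borel measures $\mu$ and $\nu_j$. Each $\nu_j$ is symmetric and satisfies $\nu_j\le\mu^{\otimes j}$ and $\nu_j\otimes\mu\le\nu_{j+1}$. Indeed, these relations hold for every $\ell$, pass to the limit on clopen sets, and extend to Borel sets.

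Hence $\nu_j$ has a symmetric density $\kappa_j:\Omega^j\to[0,1]$ with respect to $\mu^{\otimes j}$, and almost everywhere
$$\kappa_j(\omega_1,\dots,\omega_j)\le\kappa_{j+1}(\omega_1,\dots,\omega_{j+1}).\tag{3}$$

For a probability density $\varphi$ with respect to $\mu$, put $\Phi_j(\varphi)=\int\kappa_j\,\varphi^{\otimes j}\,d\mu^{\otimes j}$. This is non-decreasing in $j$ by (3), and
$$|\Phi_j(\varphi)-\Phi_j(\varphi')|\le j\|\varphi-\varphi'\|_1.\tag{4}$$

Write $\varphi_E=\mathbf 1_E/\mu(E)$. Let $E_r\subseteq\Omega$ be the set of points whose $r$-th coordinate is $1$, so that $\mu(E_r)\ge c$. If $E$ is clopen and $\mu(E)>0$, then $\Phi_j(\varphi_E)=\nu_j(E^j)/\mu(E)^j$ is the limit of the values $F_j(\omega^{-1}(E))$. Therefore
$$\Phi_{2r}(\varphi_E)-\Phi_r(\varphi_E)\ge\gamma\qquad\text{whenever }E\subseteq E_r\text{ and }\mu(E)>c/2.\tag{5}$$
This holds first for clopen $E$. It extends to Borel $E$ by (4), since clopen sets approximate Borel sets in measure.

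*Step 2: a weak limit of the sets.* The densities $\varphi_{E_r}$ are bounded by $1/c$. So along a subsequence of $r$, to which we now restrict, they converge weakly in $L^2(\mu)$ to a probability density $\varphi$.

For fixed $j$, the functions $\varphi_{E_r}^{\otimes j}$ are bounded and converge to $\varphi^{\otimes j}$ when tested against product functions. Product functions span a dense subspace of $L^2(\mu^{\otimes j})$. Hence $\Phi_j(\varphi_{E_r})\to\Phi_j(\varphi)$.

Let $H=\{\varphi>0\}$ and $E_r'=E_r\cap H$. Testing the weak convergence against $\mathbf 1_{\Omega\setminus H}$ gives $\mu(E_r\setminus H)\to0$. By (4),
$$\Phi_j(\varphi_{E_r'})\to\Phi_j(\varphi)\qquad\text{for every fixed }j.\tag{6}$$

*Step 3: an upper bound inside $H$.* Let $\Phi^*=\sup_j\Phi_j(\varphi)$. We claim that $\Phi_j(\varphi_E)\le\Phi^*$ for all $j$ and all $E\subseteq H$ of positive measure.

By (4), we may assume that $\varphi$ is bounded away from zero on $E$. Then $\varphi$ is a mixture of $\varphi_E$, with positive weight, and another density. Draw $t$ independent points from this mixture. As $t\to\infty$, with probability tending to $1$ at least $j$ of them come from the component $\varphi_E$. Conditioning on which points do, symmetry and (3) give $\Phi_t(\varphi)\ge(1-o(1))\Phi_j(\varphi_E)$. This proves the claim.

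*Step 4: the contradiction.* Fix $j$ with $\Phi_j(\varphi)>\Phi^*-\gamma/2$. For a large enough $r\ge j$ in the subsequence, we have $\mu(E_r')>c/2$, and by (6),
$$\Phi_r(\varphi_{E_r'})\ge\Phi_j(\varphi_{E_r'})>\Phi^*-\gamma.$$
Step 3 gives $\Phi_{2r}(\varphi_{E_r'})\le\Phi^*$. Together these contradict (5). ∎

### C.2 A Small Sample Is Predictable from Every Dense Set

Say that $i\in[T]$ is *$\eta$-predictable from* $B\subseteq[T]$ if $f(B\cup\{i\})-f(B)\le\eta$. The next proof combines double sampling, as used for ε-nets [HW87], with sample compression [LW86].

**Lemma 11.** *For all $c,\gamma\in(0,1)$ there is an integer $m_0(c,\gamma)$ with the following property. For every $T$ and every monotone $f:2^{[T]}\to[0,1]$, there is $m\in[m_0]$ such that a uniform $x\in[T]^m$ satisfies the following with probability at least $3/4$:*

$(\ast)$ *for every $S\subseteq[T]$ with $|S|\ge cT$, some $x_j$ is $(\gamma/m)$-predictable from some $B\subseteq S$ with $|B|\le m$.*

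*Proof.* Choose an integer $a$, depending only on $c$, with $ca\ge32$ and $(ea)^22^{-ca/16}\le1/8$. Apply Lemma 10 with parameters $c$ and $\gamma/(8a)$ to obtain $r\le r_0$. Set $m=ar$ and $m_0=ar_0$. Below, predictable means $(\gamma/m)$-predictable.

Draw a second, independent sequence $y\in[T]^m$. Let $\mathcal E$ be the event that some set of at most $2r$ of the $2m$ positions of $(x,y)$, with set of values $B$, satisfies both of the following:

- at least $cm/16$ positions hold a value predictable from $B$;
- all such positions belong to $y$.

*Upper bound on $\Pr[\mathcal E]$.* Fix $2m$ values, and swap $x_j$ with $y_j$ independently with probability $1/2$ for each $j$. This preserves the distribution of $(x,y)$. Before the swaps, there are at most $(em/r)^{2r}$ ways to choose the positions which define $B$. Each choice fixes the set of positions holding predictable values. If that set has at least $cm/16$ members, they all land in $y$ with probability at most $2^{-cm/16}$. Hence
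$$\Pr[\mathcal E]\le\left((ea)^22^{-ca/16}\right)^r\le1/8.$$

*Lower bound when $(\ast)$ fails.* Fix an $x$ for which $(\ast)$ fails, and a set $S$ which witnesses this. Let $S'\subseteq S$ be given by Lemma 10. Some $t$ with $r\le t<2r$ has
$$F_{t+1}(S')-F_t(S')\le\frac{\gamma}{8ar}=\frac{\gamma}{8m}.$$
By Markov's inequality, a uniform element of $S'$ fails to be predictable from $t$ further independent uniform elements of $S'$ with probability at most $1/8$.

The number of entries of $y$ in $S'$ is binomial with mean at least $cm/2\ge16$. By Chebyshev's inequality, it is at least $cm/4$ with probability at least $3/4$. Condition on such a set of positions. The entries there are independent and uniform in $S'$. Let $B$ be the set of values of the first $t$ of them.

At least $cm/4-2r\ge cm/8$ of these entries remain, and each is unpredictable from $B$ with probability at most $1/8$. So with probability at least $3/4$, at least half of them are predictable. No $x_j$ is predictable from $B$, because $B\subseteq S$ and $|B|\le m$. Thus $\Pr[\mathcal E\mid x]\ge9/16>1/2$.

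Comparing the two bounds, $(\ast)$ fails with probability at most $1/4$. ∎

### C.3 Proof of Lemma 4

Let $m_0$ be given by Lemma 11. For $u\in C$ and $B\subseteq[T]$, let
$$W_B(u)=\{w\in C:h_i(w)=h_i(u)\text{ for all }i\in B\}.$$

**The lists.** Fix $m\in[m_0]$ and $x\in[T]^m$. For $j\in[m]$, let $L_j(u)$ be the set of buckets of $h_{x_j}$ which contain at least an $N^{-\gamma/m}$ fraction of $W_B(u)$, for at least one $B$ with $|B|\le m$. Taking $B=\{x_j\}$ shows that $h_{x_j}(u)\in L_j(u)$. There are at most $(T+1)^m$ choices of $B$, so
$$|L_j(u)|\le L:=(T+1)^mN^{\gamma/m}.$$

Let $C_x$ consist of the vertices $v\in C$ such that for every neighbor $u\in C$ of $v$, there is $j\in[m]$ with $h_{x_j}(v)\in L_j(u)$.

**The sets.** Take $p$ with $1/(4L)<p\le1/(2L)$. Independently for each $j\in[m]$, let $R_j$ be a $p$-sample of the buckets of $h_{x_j}$. Define
$$U=\big\{v\in C_x:R_j\cap L_j(v)=\{h_{x_j}(v)\}\text{ for all }j\in[m]\big\}.$$
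The list $\mathcal U_x$ has one such set for each outcome of $(R_1,\dots,R_m)$. Since $m\le m_0$, all of this is computable in time $\mathrm{poly}(N,T)$.

**Property 1.** Let $uv$ be an edge inside $U$. Since $v\in C_x$, there is $j$ with $h_{x_j}(v)\in L_j(u)$. Since $v\in U$, also $h_{x_j}(v)\in R_j$. Since $u\in U$, the only bucket in $R_j\cap L_j(u)$ is $h_{x_j}(u)$. So $h_{x_j}$ keeps the edge.

**Property 2.** By (2) and independence, each $v\in C_x$ lies in $U$ with probability at least
$$(p/2)^m\ge(8L)^{-m}=N^{-\gamma}\big(8(T+1)^m\big)^{-m}.$$

**Property 3.** Fix $v\in C$, and define
$$f(B)=\log_N\frac{|C|}{|W_B(v)|}.$$
This function is monotone with values in $[0,1]$. Take $m$ from Lemma 11. It suffices to show that $(\ast)$ implies $v\in C_x$.

Let $u\in C$ be a neighbor of $v$, and let $S$ be the set of indices of the functions which keep $uv$. Then $|S|\ge cT$. By $(\ast)$, there are $j\in[m]$ and $B\subseteq S$ with $|B|\le m$ such that
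$$|W_{B\cup\{x_j\}}(v)|\ge N^{-\gamma/m}|W_B(v)|.$$
In other words, the bucket $h_{x_j}(v)$ contains at least an $N^{-\gamma/m}$ fraction of $W_B(v)$. Since $B\subseteq S$, we have $W_B(v)=W_B(u)$. Hence $h_{x_j}(v)\in L_j(u)$, as required. ∎
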